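# Global exact controllability of nonlinear Schrödinger equations on tori, in any time and from any open set

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the nonlinear Schrödinger equation on a rectangular torus can be steered exactly between any two states, in any prescribed time, by a source term supported in any nonempty open set. The dimension and the degree and sign of the polynomial nonlinearity are arbitrary. The regularity may be scaling-critical whenever the critical index is positive. This settles the small-time global controllability problem for these equations, which was open even for the cubic equation on the circle.

## 1. Introduction

Let $\mathbb T=\prod_{i=1}^d\mathbb R/\ell_i\mathbb Z$ with $d\ge1$, and let $\omega\subset\mathbb T$ be open and nonempty. We consider
$$
iu_t+\Delta u=f(u)+h,\qquad f(u)=\sum_{j=1}^p\lambda_j|u|^{2j}u, \tag{1}
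$$
where $p\ge1$, $\lambda_j\in\mathbb R$, $\lambda:=\lambda_p\neq0$, and the control $h$ is supported in $\omega$.

### Previous results

*Small data.* The linear equation is controllable from every $\omega$ in every time, by Jaffard [J] and Komornik [K]. Rosier and Zhang [RZ1, RZ2] proved the same for small data and power nonlinearities at subcritical regularity, on tori and on rectangles.

*Large data, large time.* The known results give a control time that depends on the size of the data.

- Laurent [L1] treated the cubic equation in dimension one.
- Dehman, Gérard and Lebeau [DGL] and Laurent [L2] treated defocusing energy-subcritical equations in dimensions two and three. They assumed the geometric control condition and a unique continuation property. Loyola [Lo] removed the second assumption.
- For the defocusing cubic equation with $d\le3$, Le Balc'h and Martin [LM] bounded the null-control time for data of energy at most $R$ by $C\log(1+R)$. Their $\omega$ contains a neighbourhood of the faces of the fundamental cube.

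Le Balc'h and Martin [LM, §1.2] ask whether one time works for all data, whether every time does, and whether the condition on $\omega$ can be weakened. See also [L3, §6.2.2].

*Large data, small time.* For localized additive controls, Zhang and Li [ZL] recently treated globally Lipschitz nonlinearities under a convexity condition, and logarithmic ones in dimension one. For power nonlinearities, the small-time results of Sarychev [S] (approximate control by finitely many modes) and Nersesyan [N] (bilinear control on the circle) use controls acting on the whole torus.

### New results

Put $s_c=\frac d2-\frac1p$. We assume throughout that
$$
s\ge s_c\ \text{ and }\ s>0,\qquad\text{or}\qquad d=p=1\ \text{ and }\ s=0. \tag{2}
$$

**Theorem 1.** *Let $\omega\subset\mathbb T$ be any nonempty open set, let $T>0$, and let $u_0,u_1\in H^s(\mathbb T)$. There is $h\in L^\infty(0,T;H^s)$, supported in $[0,T]\times\omega$, such that the solution of (1) with $u(0)=u_0$ exists on $[0,T]$, belongs to $C([0,T];H^s)$, and satisfies $u(T)=u_1$.*

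Solutions are taken in the standard space $Y^s$ recalled in §2, in which they are unique.

**Theorem 2.** *If $(d,p)\ne(1,1)$, the same holds on every rectangle in $\mathbb R^d$ with Dirichlet or Neumann conditions. The state space is the domain of $(1-\Delta)^{s/2}$ for the corresponding Laplacian.*

Theorem 1 answers the three controllability questions above. It also covers focusing and energy-supercritical equations, and the energy-critical equations in $H^1$ in dimensions three and four. We do not estimate the cost of the control. The one-dimensional cubic equation is treated only with periodic conditions.

### Method

The key idea of [RZ2] is to carry the Jaffard–Komornik theorem from $L^2$ to another space by commutators, and then to close a contraction in a dispersive norm. We carry it to a space $\mathcal H$ whose norm is invariant under multiplication by $e^{ik\cdot x}$. This gives exact null controllability of states that are small in $\mathcal H$, however large they are in $H^s$. Requiring smallness only in a weaker norm is an idea found in [L1, L2].

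We may therefore use waves of very high frequency and ignore the small oscillating errors that they leave behind. If $pd\ge2$, we launch from $\omega$ large fast waves whose resonant interaction cancels the initial state. This is inspired by the Agrachev–Sarychev method [AS, S] and by geometric optics in the Wiener algebra [CDS].

If $d=p=1$, these resonances do not exist. In the spirit of Coron's return method [C], we then use one large fast wave, which pushes the solution out of the uncontrolled interval.

## 2. Spaces and a fixed point lemma

Give $\mathbb T$ total measure one and put
$$
\Lambda=\prod_i\tfrac{2\pi}{\ell_i}\mathbb Z,\qquad q=2p+1,\qquad \mathsf P=i\partial_t+\Delta,\qquad \mathcal IF(t)=-i\int_0^te^{i(t-\tau)\Delta}F(\tau)\,d\tau .
$$
Thus $\mathsf P\mathcal IF=F$. The *spectrum* of a function is the support of its spatial Fourier transform. We work on $[0,\delta]$ with $\delta\le1$. Constants in this section do not depend on $\delta$ or on the centre $k$ below.

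For a right-continuous function $c$ on $[0,\delta]$, let
$$
\|c\|_{V^2}=\sup|c|+\sup_{t_0<\dots<t_n}\Big(\sum_j|c(t_j)-c(t_{j-1})|^2\Big)^{1/2}.
$$
For $r\ge0$ and $k\in\Lambda$, define
$$
\|g\|_{H^r_k}^2=\sum_{l\in\Lambda}\langle l-k\rangle^{2r}|\hat g(l)|^2,\qquad
\|u\|_{Y^r_k}^2=\sum_{l\in\Lambda}\langle l-k\rangle^{2r}\|e^{it|l|^2}\hat u(t,l)\|_{V^2}^2 .
$$
The spaces $Y^r=Y^r_0$ are those of Herr, Tataru and Tzvetkov [HTT]. The definitions and Minkowski's inequality give
$$
\|u(t)\|_{H^r_k}\le\|u\|_{Y^r_k},\qquad \|e^{it\Delta}g\|_{Y^r_k}=\|g\|_{H^r_k},\qquad \|\mathcal IF\|_{Y^r_k}\le2\|F\|_{L^1H^r_k}. \tag{3}
$$
For integrable $F$ we also have
$$
\|\mathcal IF\|_{Y^0}\le C\sup\Big\{\Big|\iint F\bar w\Big|:\ \|w\|_{Y^0}\le1,\ w\text{ has finite spectrum}\Big\}. \tag{4}
$$
To see this, fix a partition for each of finitely many $l$. Test against the $w$ for which $e^{it|l|^2}\hat w(t,l)$ is the step function whose values are the increments of $e^{it|l|^2}\widehat{\mathcal IF}(t,l)$. The $V^2$ norm of a step function is at most three times the $\ell^2$ norm of its values.

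We use the following Strichartz estimate of Killip and Vişan [KV, Theorem 1.1 and §1.1], which builds on [B, BD]. If the spectrum of $u$ lies in a cube of side $L\ge1$, with any centre, then
$$
\|u\|_{L^\rho_{t,x}}\le CL^{\gamma(\rho)}\|u\|_{Y^0}\qquad\text{whenever }\ \gamma(\rho):=\frac d2-\frac{d+2}\rho>0. \tag{5}
$$
For $d=1$ we also use $\|u\|_{L^4_{t,x}}\le C\|u\|_{Y^0}$. This is Zygmund's $L^4$ estimate (see [B]), transferred to $Y^0$ in the same way as (5).

Set $s_0=s$ if $pd\ge2$, and $s_0=0$ if $d=p=1$. Define Banach spaces $\mathcal H\subset L^2$ and $\mathcal Y\subset Y^0$ by
$$
\|g\|_{\mathcal H}=\inf_{g=\sum_kg_k}\sum_{k\in\Lambda}\|g_k\|_{H^{s_0}_k},\qquad
\|u\|_{\mathcal Y}=\inf_{u=\sum_ku_k}\sum_{k\in\Lambda}\|u_k\|_{Y^{s_0}_k}.
$$
They contain $H^s$ and $Y^s$ respectively, and sharp Fourier projections have norm at most one on them. We also use the algebra norm $\|F\|_{\mathcal A}=\sum_l\sup_t|\hat F(t,l)|$. Splitting $F$ into single modes gives
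$$
\|F(t)\|_{\mathcal H}\le\|F\|_{\mathcal A},\qquad \|\mathcal IF\|_{\mathcal Y}\le2\delta\|F\|_{\mathcal A},\qquad \|\mathcal IF\|_{\mathcal A}\le\delta\|F\|_{\mathcal A}. \tag{6}
$$
The *dyadic pieces of $u$ about $k$* are its projections $u_L$ to $L\le\langle l-k\rangle<2L$, for $L=1,2,4,\dots$.

**Lemma 3.** $\displaystyle\iint|w|^2|v|^{2p}\le C\|w\|_{Y^0}^2\|v\|_{\mathcal Y}^{2p}$.

*Proof.* For $d=p=1$ this is the $L^4$ estimate. Let $pd\ge2$, so that $s_c\ge0$. By the triangle inequality in $L^{2p}(|w|^2dx\,dt)$, it suffices to prove the bound with $\|v\|_{Y^s_k}$ on the right. By Fatou's lemma we may assume finite spectra.

Expand $v^p\bar v^p$ into products of dyadic pieces about $k$, of sizes $L_1\ge\dots\ge L_{2p}$. Such a product has spectrum in $|l|\le CL_1$. Split $w=\sum w_Q$ over disjoint frequency cubes of side $L_1$. Only pairs of cubes at distance $O(L_1)$ contribute, and $\sum\|w_Q\|_{Y^0}^2=\|w\|_{Y^0}^2$.

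Suppose that $3/\rho+(2p-1)/\tilde\rho\le1$ and $\gamma(\rho),\gamma(\tilde\rho)>0$. By Hölder's inequality and (5), the product contributes at most
$$
C\|w\|_{Y^0}^2\,L_1^{3\gamma(\rho)}\prod_{j\ge2}L_j^{\gamma(\tilde\rho)}\prod_{j\ge1}\|v_{L_j}\|_{Y^0}.
$$
We choose the exponents so that, for some $\eta>0$,
$$
L_1^{3\gamma(\rho)}\prod_{j\ge2}L_j^{\gamma(\tilde\rho)}\le\prod_{j\ge1}L_j^s\,\prod_{j\ge2}(L_j/L_1)^\eta .
$$
If $s_c=0$, take $\rho=\tilde\rho$ slightly larger than $2p+2$, the value at which $\gamma$ vanishes. If $s_c>0$, take $\eta$ small and define the exponents by $\gamma(\tilde\rho)=s_c+\eta$ and $3\gamma(\rho)=s_c-(2p-1)\eta$. Then $3/\rho+(2p-1)/\tilde\rho=1$.

Put $a_L=L^s\|v_L\|_{Y^0}$ and $A_L=\sum_{L'\le L}(L'/L)^\eta a_{L'}$. Since $\|A\|_{\ell^\infty}\le\|A\|_{\ell^2}\le C\|a\|_{\ell^2}$, we have $\sum_La_LA_L^{2p-1}\le C\|a\|_{\ell^2}^{2p}$. This sums the contributions. ∎

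**Lemma 4.** *Let $1\le m\le q$ and $\Pi=\tilde u_1\cdots\tilde u_m$, where each $\tilde u_j$ is $u_j$ or $\bar u_j$. Put $\Theta=\delta^{(q-m)/(2p)}\|c\|_{\mathcal A}$. Then*
$$
\|\mathcal I(c\Pi)\|_{\mathcal Y}\le C\Theta\prod_j\|u_j\|_{\mathcal Y}.
$$
*If $c$ is smooth, there is a constant $C_c$, depending on $c$, such that*
$$
\|\mathcal I(c\Pi)\|_{Y^s}\le C\Theta\sum_j\|u_j\|_{Y^s}\prod_{i\ne j}\|u_i\|_{\mathcal Y}+C_c\prod_j\|u_j\|_{\mathcal Y}.
$$

*Proof.* First let $c=c_l(t)e^{il\cdot x}$. For any $j$, Hölder's inequality for the measure $|wu_j|\,dx\,dt$ gives
$$
\iint|w\Pi|\le\Big(\iint|wu_j|\Big)^{\frac{q-m}{2p}}\prod_{i\ne j}\Big(\iint|wu_j||u_i|^{2p}\Big)^{\frac1{2p}}.
$$
By Cauchy–Schwarz, Lemma 3 and (4),
$$
\|\mathcal I(c\Pi)\|_{Y^0}\le C\Theta\|u_j\|_{Y^0}\prod_{i\ne j}\|u_i\|_{\mathcal Y}. \tag{7}
$$
Taking $w=1$ also shows that $\Pi\in L^1_{t,x}$.

Now let $k=l\pm k_1\pm\dots\pm k_m$, with minus signs at the conjugated factors. We claim that for $r\in\{s_0,s\}$,
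$$
\|\mathcal I(c\Pi)\|_{Y^r_k}\le C\Theta\sum_j\|u_j\|_{Y^r_{k_j}}\prod_{i\ne j}\|u_i\|_{\mathcal Y}. \tag{8}
$$
For $r=0$ this is (7). For $r>0$, decompose each $u_i$ dyadically about $k_i$ and write $\Pi=\sum_{j,L}\Pi_{j,L}$. In $\Pi_{j,L}$, the $j$th factor is its piece of size $L$, the earlier factors are truncated to sizes $<L$, and the later ones to sizes $\le L$.

The spectrum of $c\Pi_{j,L}$ lies within distance $CL$ of $k$. By (7), the dyadic piece of $\mathcal I(c\Pi)$ of size $L'$ about $k$ has $Y^r_k$ norm at most
$$
C\Theta\sum_j\sum_{L\ge L'/C}(L'/L)^r\,L^r\|u_{j,L}\|_{Y^0}\prod_{i\ne j}\|u_i\|_{\mathcal Y}.
$$
Young's inequality in $\ell^2$ gives (8).

The first assertion follows from (8) with $r=s_0$, by summing over $l$ and over decompositions of the $u_j$. For the second, take all $k_j=0$ and use
$$
\|\cdot\|_{Y^s}\le C\|\cdot\|_{Y^s_l}+C\langle l\rangle^s\|\cdot\|_{Y^0}.
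$$
Then apply (7) and (8) and sum over $l$. ∎

Put $\mathcal N_B(v)=\mathcal I\big(f(B+v)-f(B)\big)$. Each monomial here has degree $m\ge1$ in $v$ and degree $m'$ in $B$, with $3\le m+m'\le q$. Suppose that $\delta^{1/(2p)}\|B\|_{\mathcal A}$, $\|v\|_{\mathcal Y}$ and $\|v'\|_{\mathcal Y}$ are at most $\eta\le1$. Lemma 4 gives
$$
\|\mathcal N_B(v)-\mathcal N_B(v')\|_{\mathcal Y}\le C\eta^2\|v-v'\|_{\mathcal Y},\qquad
\|\mathcal N_B(v)\|_{Y^s}\le C\eta^2\|v\|_{Y^s}+C_B, \tag{9}
$$
the second bound for smooth $B$.

**Lemma 5.** *For each $M\ge1$ there is $\eta_M>0$, independent of $\delta$, with the following property. Let $\mathcal L$ be a linear operator of norm at most $M$ on both $\mathcal Y$ and $Y^s$. Let $B$ be smooth and $y\in Y^s$, with*
$$
\delta^{1/(2p)}\|B\|_{\mathcal A}\le\eta_M,\qquad\|y\|_{\mathcal Y}\le\eta_M .
$$
*Then $v=\mathcal L(y+\mathcal N_B(v))$ has a solution $v\in Y^s$ with $\|v\|_{\mathcal Y}\le2M\|y\|_{\mathcal Y}$.*

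*Proof.* Choose $\eta_M$ so that $\eta=2M\eta_M\le1$ and $MC\eta^2\le\frac12$, with $C$ from (9). The map is then a contraction on the ball of radius $2M\|y\|_{\mathcal Y}$ in $\mathcal Y$. Its iterates from $0$ satisfy $\|v_{n+1}\|_{Y^s}\le\frac12\|v_n\|_{Y^s}+\text{const}$. By Fatou's lemma their limit is in $Y^s$. ∎

A *solution* of (1) is a function $u\in Y^s$ with $u=e^{it\Delta}u(0)+\mathcal I(f(u)+h)$. Its Fourier coefficients are continuous, so $u\in C_tH^s$ by dominated convergence. Solutions can be concatenated in time.

They are also unique. Given two solutions $u,u'$ with the same data and control, let $B$ be a large Fourier truncation of $u$. The high-frequency tails of $u$ and $u'$ are small in $Y^s$. The remaining finitely many modes of $u-u'$ are small in $Y^s$ on a short interval, since $f(u),f(u')\in L^1_{t,x}$. So (9) applies to $u-B$ and $u'-B$ and gives $u=u'$ on that interval. Uniqueness on the whole interval follows by continuity.

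## 3. Exact control of states that are small in $\mathcal H$

We prove both theorems together, using the reflection argument of [RZ2]. For Theorem 1, let $\Gamma$ be the trivial group and $\kappa=1$.

For Theorem 2, write the rectangle as $\prod(0,\ell_i/2)$. Let $\Gamma$ be the group of sign changes of the coordinates, and replace $\omega$ by $\Gamma\omega$. Put $\kappa(R)=\det R$ for Dirichlet conditions and $\kappa=1$ for Neumann conditions.

In each case the state space is identified with the *symmetric* functions in $H^s(\mathbb T)$, those with $u(Rx)=\kappa(R)u(x)$ for $R\in\Gamma$. Fix a $\Gamma$-invariant $\chi\in C_c^\infty(\omega)$ with $\chi\ge0$ and $\hat\chi(0)=1$. The map $f$, the group $e^{it\Delta}$ and multiplication by $\chi$ preserve symmetry. Hence so do all the constructions and iterations in §§3–4.

**Proposition 6.** *For every $\delta\in(0,1]$ there is $\eta>0$ such that every symmetric $u_0\in H^s$ with $\|u_0\|_{\mathcal H}\le\eta$ can be steered to $0$ in time $\delta$ by a control in $C([0,\delta];H^s)$ supported in $\omega$.*

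*Proof.* The Jaffard–Komornik theorem [J, K; see also KL, Chapter 8] states that, for every nonempty open $\omega'\subset\mathbb T$ and every $\delta>0$,
$$
\|g\|_{L^2}^2\le C\int_0^\delta\|e^{it\Delta}g\|_{L^2(\omega')}^2\,dt .
$$
Hence $G=\int_0^\delta e^{-it\Delta}\chi e^{it\Delta}dt$ is invertible on $L^2$.

Let $\tau_a$ be translation by $a\in\mathbb T$. Conjugating $G$ by $\tau_a$ only translates $\chi$, so $a\mapsto\tau_aG\tau_{-a}$ is smooth in operator norm. Therefore $a\mapsto\tau_aG^{-1}\tau_{-a}$ is smooth as well. In other words, all iterated commutators of $G^{-1}$ with the derivatives $\partial_{x_i}$ are bounded. Its Fourier matrix thus satisfies
$$
|(G^{-1})_{ll'}|\le C_n\langle l-l'\rangle^{-n}\qquad\text{for all }n.
$$

By the inequalities of Peetre and Young, for any matrix $E$,
$$
|E_{ll'}|\le e(l-l')\quad\Longrightarrow\quad\|E\|_{H^r_k\to H^r_k}\le C_r\sum_{j\in\Lambda}\langle j\rangle^re(j). \tag{10}
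$$
So $G^{-1}$ and multiplication by $\chi$ are bounded on $H^r_k$, uniformly in $k$. Define
$$
\mathcal Ky(t)=-i\chi e^{it\Delta}G^{-1}e^{-i\delta\Delta}y(\delta),\qquad\mathcal L=\mathrm{Id}+\mathcal I\mathcal K .
$$
Then $\mathcal Ly(0)=y(0)$ and $\mathcal Ly(\delta)=0$. By (3), $\mathcal L$ is bounded on $Y^r_k$ uniformly in $k$, hence on $\mathcal Y$ and on $Y^s$.

Apply Lemma 5 with $B=0$ and $y=e^{it\Delta}u_0$. The fixed point $u$ solves (1) with $h=\mathcal K(y+\mathcal If(u))$, and $u(\delta)=0$. ∎

The rest of the paper proves the following statement.

**Proposition 7.** *In the setting of either theorem, let $u_0\in H^s$ be symmetric and let $\eta,T>0$. Some control in $L^\infty_tH^s$, supported in $\omega$, steers $u_0$ in time at most $T$ to a symmetric state of $H^s$ whose $\mathcal H$ norm is at most $\eta$.*

*Proof of Theorems 1 and 2.* Take $\eta$ from Proposition 6 with $\delta=\min(T/4,1)$. Propositions 7 and 6 steer $u_0$ to $0$ in time at most $T/2$, and likewise $\bar u_1$. The map $(u,h)(t)\mapsto(\bar u,\bar h)(T-t)$ preserves (1). It turns the second trajectory into one from $0$ to $u_1$. Join the two by the zero solution. ∎

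## 4. Proof of Proposition 7 when $pd\ge2$

### 4.1. Resonant frequencies

Let $\sigma=(1,-1,1,\dots,-1,1)\in\mathbb Z^q$.

**Lemma 8.** *For each $n\in\Lambda$ there are $k_1,\dots,k_q\in\Lambda$, depending on an integer $N$, such that as $N\to\infty$:*

1. *$\sum\sigma_jk_j=n$ and $\sum\sigma_j|k_j|^2\to|n|^2$;*
2. *$|l\cdot\sum m_jk_j|\to\infty$ for every $l\in\Lambda\setminus\{0\}$ and every $m\in\mathbb Z^q\setminus\mathbb Z\sigma$.*

*Proof.* We first find $\Xi,Z\in\Lambda^p\subset\mathbb R^{pd}$ such that
$$
|\Xi\cdot Z|\le1/N,\qquad|\Xi\cdot A+Z\cdot A'|\ge N \tag{11}
$$
for the finitely many pairs $(A,A')\in\Lambda^p\times\Lambda^p$ with $0<|A|+|A'|\le N$.

A lattice of full rank is not contained in finitely many proper subspaces. Since $pd\ge2$, we can therefore choose $Z\ne0$ that is parallel to none of the nonzero $A$ and orthogonal to none of the nonzero $A'$. After multiplying $Z$ by a large integer, $|Z\cdot A'|\ge N$ for these $A'$.

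Next choose a real vector $e\perp Z$ with $e\cdot A\ne0$ for all the nonzero $A$. By Dirichlet's approximation theorem, there are arbitrarily large $t$ for which some $\Xi\in\Lambda^p$ satisfies $|\Xi-te|\le1/(N|Z|)$. For large $t$, (11) holds.

Write $\Xi=(\xi_j)_{j=1}^p$ and $Z=(\zeta_j)_{j=1}^p$. Put $n_j=n+\zeta_1+\dots+\zeta_j$, with $n_0=n$, and
$$
k_{2j-1}=n_{j-1}+\xi_j,\qquad k_{2j}=n_j+\xi_j\quad(1\le j\le p),\qquad k_q=n_p .
$$
Then
$$
k_{2j-1}-k_{2j}+n_j=n_{j-1},\qquad|k_{2j-1}|^2-|k_{2j}|^2+|n_j|^2=|n_{j-1}|^2-2\xi_j\cdot\zeta_j .
$$
Summing over $j$ proves the first assertion. Moreover,
$$
\sum_i m_ik_i=\Big(\sum_im_i\Big)n+\sum_j(m_{2j-1}+m_{2j})\,\xi_j+\sum_j\Big(\sum_{i\ge2j}m_i\Big)\zeta_j .
$$
The coefficients of all the $\xi_j$ and $\zeta_j$ vanish only if $m=m_q\sigma$. So (11) gives the second assertion. ∎

### 4.2. An approximate trajectory

For $k\in\Lambda$, let
$$
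\Phi_k(t,x)=\sum_{R\in\Gamma}\kappa(R)e^{i(Rk\cdot x-|k|^2t)} .
$$
Then $\mathsf P\Phi_k=0$. Approximate $u_0$ in $H^s$ by a finite sum $g=\sum_ng_n\Phi_n(0)$. All sums over $n$ below run over this finite set.

Choose nonnegative $\phi_n\in C_c^\infty(0,1)$ with disjoint supports and $\int\phi_n^q=1$. Choose $z_n\in\mathbb C$ with
$$
\lambda\,p!\,(p+1)!\,|z_n|^{2p}z_n=-ig_n . \tag{12}
$$

Consider the finitely many $m\in\mathbb Z^q\setminus\{\sigma\}$ with $\sum m_j=1$ and $\sum|m_j|\le q$. None is parallel to $\sigma$. So we can fix $\nu\in\mathbb R^q$ with $\sigma\cdot\nu=0$ and $m\cdot\nu\ne0$ for all of them.

For a large parameter $M$, and with the $k_j$ given by Lemma 8 for the index $n$, set
$$
W_n=\sum_{j=1}^qe^{iM\nu_jt}\,\Phi_{k_j}.
$$
On $[0,\delta]$, define
$$
a=\sum_ng_n\Phi_n\int_{t/\delta}^1\phi_n^q,\qquad b=\delta^{-1/q}\sum_nz_n\phi_n(t/\delta)W_n,\qquad h=\chi\,\mathsf Pb .
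$$
The control $h$ is smooth and supported in $\omega$. The function $a+b$ equals $g$ at $t=0$ and vanishes at $t=\delta$. Also $\|a\|_{\mathcal A}\le C_g$ and $\|b\|_{\mathcal A}\le C_g\delta^{-1/q}$. Here and below $C_g$ is independent of $\delta$, $M$ and $N$.

We have $\mathsf P(a+b)-f(a+b)-h=\mathcal R_1+\mathcal R_2+\mathcal R_3$, where
$$
\mathcal R_1=(1-\chi)\mathsf Pb,\qquad\mathcal R_2=\mathsf Pa-\lambda|b|^{2p}b,\qquad\mathcal R_3=\lambda|b|^{2p}b-f(a+b).
$$
Fix $\delta$. For $\phi\in C^1([0,\delta])$, integration by parts gives
$$
\big\|\mathcal I\big(\phi(t)e^{i(K\cdot x-\Omega t)}\big)\big\|_{\mathcal A}\le C_\phi\,\langle|K|^2-\Omega\rangle^{-1}. \tag{13}
$$

*The term $\mathcal R_1$.* Since $\hat\chi(0)=1$, it is a finite sum of series
$$
\sum_{l\ne0}\hat\chi(l)\,\phi(t)\,e^{i((Rk_j+l)\cdot x-|k_j|^2t)},
$$
with $\phi$ independent of $N$. For each $l\neq0$, the quantity
$$
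|Rk_j+l|^2-|k_j|^2=2k_j\cdot Rl+|l|^2
$$
tends to infinity in modulus, by Lemma 8(2). By (13) and dominated convergence, $\|\mathcal I\mathcal R_1\|_{\mathcal A}\to0$ as $N\to\infty$, for each fixed $M$.

*The term $\mathcal R_2$.* The supports of the $\phi_n$ are disjoint, so
$$
\mathcal R_2=\delta^{-1}\sum_n\phi_n(t/\delta)^q\Big(-ig_n\Phi_n-\lambda|z_n|^{2p}z_n\,W_n^{p+1}\overline{W_n}^{\,p}\Big).
$$
Expand $W_n^{p+1}\overline{W_n}^{\,p}$. This gives a finite list of terms
$$
\pm e^{iM(m\cdot\nu)t}e^{i(K\cdot x-\Omega t)},\qquad\Omega=\sum_jm_j|k_j|^2,
$$
indexed independently of $M$ and $N$. Here $m_j$ is the number of unconjugated occurrences of the index $j$ minus the number of conjugated ones. Pass to a subsequence in $N$ along which every $|K|^2-\Omega$ has a limit in $[-\infty,\infty]$.

If $m\ne\sigma$, then (13) bounds the contribution of the term to $\|\mathcal I\mathcal R_2\|_{\mathcal A}$ by
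$$
C\langle|K|^2-\Omega+M\,m\cdot\nu\rangle^{-1}.
$$
This tends to zero when first $N\to\infty$ and then $M\to\infty$.

If $m=\sigma$, each index occurs exactly once. Thus $\Omega\to|n|^2$ and $K=\sum\sigma_jR_jk_j$ for some $R_j\in\Gamma$. There are two cases.

- If the $R_j$ are not all equal, apply Lemma 8(2) in a coordinate where their signs differ. It gives $|K|\to\infty$, so the contribution tends to zero by (13).
- The terms with all $R_j$ equal add up to $p!\,(p+1)!\,e^{i(|n|^2-\Omega)t}\Phi_n$. By (12), they cancel $-ig_n\Phi_n$ in the limit $N\to\infty$.

Hence $\lim_{M\to\infty}\limsup_{N\to\infty}\|\mathcal I\mathcal R_2\|_{\mathcal A}=0$.

*The term $\mathcal R_3$.* Each of its monomials has degree at most $q-1$ in $b$. By (6), $\|\mathcal I\mathcal R_3\|_{\mathcal A}\le C_g\delta^{1/q}$.

For each $\delta$ we can therefore choose $M$, and then $N$, so that
$$
e:=\mathcal I(\mathcal R_1+\mathcal R_2+\mathcal R_3)\qquad\text{satisfies}\qquad\|e\|_{\mathcal A}\le C_g\delta^{1/q}.
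$$

### 4.3. The exact trajectory

The function $B=a+b-e$ is smooth and satisfies
$$
\mathsf PB=f(a+b)+h,\qquad B(0)=g,\qquad B(\delta)=-e(\delta).
$$
Since $q>2p$,
$$
\delta^{1/(2p)}\|B\|_{\mathcal A}\le C_g\,\delta^{1/(2p)-1/q}\longrightarrow0\qquad(\delta\to0).
$$
Put $y=e^{it\Delta}(u_0-g)+\mathcal I\big(f(B)-f(a+b)\big)$. Then $y\in Y^s$, and by (6),
$$
\|y\|_{\mathcal Y}\le\|u_0-g\|_{H^s}+C_g\delta^{2/q}.
$$

Take $g$ close to $u_0$, and then $\delta$ small. Lemma 5 with $\mathcal L=\mathrm{Id}$ gives $v=y+\mathcal N_B(v)$ in $Y^s$. The function $u=B+v$ solves (1) with control $h$ and $u(0)=u_0$. Finally,
$$
\|u(\delta)\|_{\mathcal H}\le\|e\|_{\mathcal A}+2\|y\|_{\mathcal Y}\le2\|u_0-g\|_{H^s}+C_g\delta^{1/q},
$$
which is as small as we wish. ∎

## 5. Proof of Proposition 7 for the cubic equation on the circle

Now $\mathbb T=\mathbb R/\ell\mathbb Z$, $f(u)=\lambda|u|^2u$, $\mathcal H=L^2$ and $\mathcal Y=Y^0$.

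### 5.1. Reduction to smooth solutions on an interval

**Lemma 9.** *Every $u_0\in H^s$ can be steered to a trigonometric polynomial in arbitrarily small time, by a control in $C_tH^s$ supported in $\omega$.*

*Proof.* Let $G$ be as in Proposition 6, and let $P$ be the projection to frequencies $|l|>K$. The matrix of $\delta^{-1}G$ has diagonal entries $1$. For $j\ne0$, its $(l,l-j)$ entry has modulus at most
$$
|\hat\chi(j)|\min\Big(1,\frac2{\delta|j|\,|2l-j|}\Big).
$$
For fixed $\delta$, (10) and dominated convergence show that $\delta^{-1}PGP-P\to0$ as $K\to\infty$, in operator norm on both $L^2$ and $H^s$. So for large $K$, the operator $PGP$ is invertible on the range of $P$, with inverse of norm at most $2/\delta$ in both spaces. Put
$$
\mathcal Ky=-i\chi e^{it\Delta}(PGP)^{-1}Pe^{-i\delta\Delta}y(\delta),\qquad\mathcal L=\mathrm{Id}+\mathcal I\mathcal K .
$$
Then $P\mathcal Ly(\delta)=0$. By (3), the norms of $\mathcal L$ on $Y^0$ and $Y^s$ are bounded by some $M$ independent of $\delta$.

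Choose a trigonometric polynomial $g$ with $\|u_0-g\|_{L^2}\le\eta_M/2$. Put $B=e^{it\Delta}g$ and $y=e^{it\Delta}(u_0-g)+\mathcal If(B)$. For small $\delta$, Lemma 5 gives a fixed point $v$. Then $u=B+v$ solves (1) with $h=\mathcal K(y+\mathcal N_B(v))$ and $u(0)=u_0$. Since $Pv(\delta)=0$, the state $u(\delta)$ has finite spectrum. ∎

Write $H^\infty=\bigcap_rH^r(\mathbb R)$.

**Proposition 10.** *Let $\psi\in C^\infty([0,T];H^\infty)$ solve $\mathsf P\psi=f(\psi)$ on the line. Let $J$ be a compact interval and $\eta>0$. There is a smooth solution $\tilde u$ of the same equation on $[0,T]\times J$ with $\tilde u(0)=\psi(0)$ on $J$ and $\|\tilde u(T)\|_{L^2(J)}\le\eta$.*

This implies Proposition 7. By Lemma 9 we may assume that $u_0$ is smooth, and by translation that $0\in\omega$. Let $J=[0,\ell]$, and choose $\psi(0)\in C_c^\infty(\mathbb R)$ equal to $u_0$ on $J$. After decreasing $T$, the smooth solution $\psi$ exists on $[0,T]$.

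Take $\vartheta\in C_c^\infty((0,\ell);[0,1])$ equal to $1$ near $\mathbb T\setminus\omega$, and set
$$
u=\vartheta\tilde u+(1-\vartheta)(1-t/T)u_0 .
$$
This function is smooth on $[0,T]\times\mathbb T$, and $h=\mathsf Pu-f(u)$ is supported in $\omega$. Moreover $u(0)=u_0$, and $u(T)=\vartheta\tilde u(T)$ is as small as we wish in $L^2$.

It remains to prove Proposition 10.

### 5.2. A fast wave that translates the solution

Fix a real $a\in C_c^\infty(0,T)$ and put
$$
\mu=\lambda a^2,\qquad X(t)=2\int_0^t\mu,\qquad(\mathcal T\varphi)(t,x)=e^{i\mu(t)x-\frac i2\int_0^t\mu^2}\,\varphi(t,x-X(t)).
$$
Direct differentiation gives the Avron–Herbst identity [AH]
$$
\big(\mathsf P+\mu'x+\tfrac12\mu^2\big)\mathcal T=\mathcal T\,\mathsf P . \tag{14}
$$
Let $v=\mathcal T\psi$. Since $\lambda\ne0$, we can choose $a$ with $|X(T)|$ so large that
$$
\|v(T)\|_{L^2(J)}=\|\psi(T)\|_{L^2(J-X(T))}\le\eta/2 . \tag{15}
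$$
From now on $a$ is fixed, and constants may depend on it.

For large $N$, put $\varepsilon=N^{-1/2}$ and $\theta=Nx-N^2t+N\int_0^t\mu$. The function $e^{-iNX(t)}U$ solves the cubic equation exactly when
$$
\mathcal E(U):=\mathsf PU+2N\mu U-f(U)=0 .
$$

Let $J'$ be a compact interval containing $J$ in its interior. A *profile* is a finite sum $U=\sum_mU_me^{im\theta}$, where each $U_m$ is a Laurent polynomial in $\varepsilon$ with coefficients in $C^\infty([0,T]\times J')$ independent of $N$. We call $U_m$ the $m$th mode. For profiles, $O(\varepsilon^j)$ means that only powers $\ge j$ occur. If $U$ is a profile, then so is $\mathcal E(U)$, with modes
$$
\mathcal E_m=\varepsilon^{-4}m(1-m)U_m+\varepsilon^{-2}\big(2im\partial_x+(2-m)\mu\big)U_m+\mathsf PU_m-f(U)_m . \tag{16}
$$

**Lemma 11.** *There is a smooth function $A$ such that, for every $j\ge1$, there are a smooth function $v^*$ and a profile*
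$$
U=\varepsilon^{-1}ae^{i\theta}+v+\varepsilon(Ae^{i\theta}+v^*)+O(\varepsilon^2) \tag{17}
$$
*with $U=\psi$ for $t$ near $0$ and*
$$
\mathcal E_0=O(\varepsilon^j),\qquad\mathcal E_1=O(\varepsilon^{j-1}),\qquad\mathcal E_m=O(\varepsilon^{j-2})\quad(m\ne0,1). \tag{18}
$$

*Proof.* For $j=1$, take $U=\varepsilon^{-1}ae^{i\theta}+v+\varepsilon Ae^{i\theta}+\varepsilon^2ce^{2i\theta}$. Since $\mu=\lambda a^2$, the terms of order $\varepsilon^{-3}$ in $\mathcal E_1$ and of order $\varepsilon^{-2}$ in $\mathcal E_0$ cancel. By (16), condition (18) reduces to the following equations, in modes $2$, $1$ and $0$:
$$
\begin{aligned}
-2c&=\mu\bar v,\\
2iA_x+ia'&=2\mu\operatorname{Re}A+2\lambda a|v|^2,\\
\mathsf Pv&=f(v)+4\lambda av\operatorname{Re}A+\mu\bar c .
\end{aligned}
$$
Take $c=-\mu\bar v/2$ and $\operatorname{Re}A=-a'x/2$. Obtain $\operatorname{Im}A$ by integrating the real part of the second equation from the left endpoint of $J'$. The third equation becomes $(\mathsf P+\mu'x+\frac12\mu^2)v=f(v)$, which holds by (14).

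Now assume (18) for some $j\ge1$, and let $R_m$ be the coefficient in $\mathcal E_m$ of the power displayed there. Add to $U$ the profile
$$
V=\varepsilon^jv_j+\varepsilon^{j+1}A_je^{i\theta}+\varepsilon^{j+2}\sum_{m\ne0,1}c_me^{im\theta}.
$$
This preserves the form (17).

The terms of $f(U+V)$ that are at least quadratic in $V$ are $O(\varepsilon^{2j-1})$ in modes $\pm1$ and $O(\varepsilon^{2j})$ in all other modes. They are therefore allowed in (18) at level $j+1$.

The linear terms are $\lambda(2|U|^2V+U^2\bar V)$, and (17) gives
$$
\begin{aligned}
|U|^2&=\varepsilon^{-2}a^2+2\varepsilon^{-1}a\operatorname{Re}(\bar ve^{i\theta})+|v|^2+2a\operatorname{Re}A+2a\operatorname{Re}(\overline{v^*}e^{i\theta})+O(\varepsilon),\\
U^2&=\varepsilon^{-2}a^2e^{2i\theta}+2\varepsilon^{-1}ave^{i\theta}+v^2+2aAe^{2i\theta}+2av^*e^{i\theta}+O(\varepsilon).
\end{aligned}
$$
In mode $0$, the terms of order $\varepsilon^{j-2}$ cancel in (16), and there are none of order $\varepsilon^{j-1}$. Thus (18) holds at level $j+1$ provided that
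$$
\begin{aligned}
m(1-m)c_m-\mathbf 1_{m=2}\,\mu\bar v_j&=-R_m\qquad(m\ne0,1),\\
2i\partial_xA_j-2\mu\operatorname{Re}A_j-4\lambda a\operatorname{Re}(\bar vv_j)&=-R_1,\\
(\mathsf P+\mu'x)v_j-\mu\bar c_2-\lambda(2|v|^2v_j+v^2\bar v_j)-4\lambda av\operatorname{Re}A_j&=-R_0 .
\end{aligned}
$$

This system is triangular. The imaginary part of the second equation gives $\operatorname{Re}A_j$ by integration from the left endpoint of $J'$. Substituting $c_2=(R_2-\mu\bar v_j)/2$ in the third gives
$$
\big(\mathsf P+\mu'x+\tfrac12\mu^2\big)v_j-\lambda(2|v|^2v_j+v^2\bar v_j)=F_j,
$$
where $F_j$ is known, smooth, and zero for $t$ near $0$. Extend $F_j$ smoothly to $[0,T]\times\mathbb R$, with compact support and still zero for $t$ near $0$.

By (14), the substitution $v_j=\mathcal T\varphi$ turns this equation into
$$
\mathsf P\varphi-\lambda(2|\psi|^2\varphi+\psi^2\bar\varphi)=\mathcal T^{-1}F_j .
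$$
This linear equation has a solution in $C^\infty([0,T];H^\infty)$ with $\varphi(0)=0$. The real part of the second equation then gives $\operatorname{Im}A_j$, by integration from the same endpoint, and the first equation gives the $c_m$. Only finitely many $c_m$ are nonzero, and all the corrections vanish for $t$ near $0$. ∎

### 5.3. Uniform linear stability

The linearization at $U$ has coefficients of size $N$. The next lemma shows that they cause no growth in $N$, because the frequencies they amplify leave a bounded region at speed comparable to $N$. The proof combines a normal form with a positive commutator of Doi's type [D]. In this subsection $\|\cdot\|$ is the norm of $L^2(\mathbb R)$.

**Lemma 12.** *Let $\alpha,\beta_1,\beta_2,\beta_3\in C_c^\infty([0,T]\times\mathbb R)$ be independent of $N$, and let $V_1,V_2$ be bounded uniformly in $N$. Put*
$$
\mathcal Sz=(\beta_1e^{i\theta}+\beta_2e^{-i\theta})z+\beta_3e^{i\theta}\bar z,\qquad
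\mathcal Vz=N\alpha e^{2i\theta}\bar z+\sqrt N\,\mathcal Sz+V_1z+V_2\bar z .
$$
*There is $C$ such that, for all large $N$ and all $T'\le T$, every $z\in C^1([0,T'];H^\infty)$ with $\mathsf Pz=\mathcal Vz+F$ and $z(0)=0$ satisfies*
$$
\|z\|_{L^\infty L^2}\le C\|F\|_{L^1L^2}.
$$

*Proof.* Let $D=-i\partial_x$. For a Schwartz function $b$, Young's inequality on the Fourier side gives two facts.

- **(a)** If $\pi$ is bounded and Lipschitz, then $\|[b,\pi(D/N)]\|_{L^2\to L^2}\le C/N$.
- **(b)** If the spectra of $y_1$ and $y_2$ are at distance at least $N/4$, then $|\langle by_1,y_2\rangle|\le CN^{-1}\|y_1\|\|y_2\|$.

*Step 1: normal form.* Take a real $\varpi\in C_c^\infty(\frac12,\frac32)$ equal to $1$ near $1$. Put
$$
Q=\varpi(D/N),\qquad m(\xi)=\frac{1-\varpi(\xi)}{2(\xi-1)^2},\qquad y=m(D/N)z,\qquad w=z+N^{-1}\alpha e^{2i\theta}\bar y .
$$
Then $\|w-z\|\le C\|z\|/N$. A direct computation gives
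$$
\mathsf P(e^{2i\theta}\bar y)=-e^{2i\theta}\,\overline{2(D-N)^2y+2N\mu y+\mathsf Py},\qquad2(D-N)^2y=N^2(1-Q)z .
$$
We have $\|\mathsf Py\|\le CN\|z\|+C\|F\|$. Since $\xi m(\xi)$ is bounded, we also have $\|[\mathsf P,\alpha](e^{2i\theta}\bar y)\|\le CN\|z\|$. Therefore
$$
\mathsf Pw=H:=N\alpha e^{2i\theta}\,\overline{Qw}+\sqrt N\,\mathcal Sw+F',\qquad\|F'\|\le C(\|w\|+\|F\|). \tag{19}
$$

*Step 2: a weighted energy.* Let $[x_1,x_2]$ contain the spatial supports of $\alpha$ and the $\beta_i$, and put $K=1+80\|\alpha\|_\infty$. There is a real Schwartz function $g$ with compact spectrum such that
$$
g^2\ge K(1+\rho_+)\ \text{ on }[x_1,x_2],\qquad\text{where }\ \rho_+(x)=\int_x^\infty g^2,\quad\rho_-(x)=\int_{-\infty}^xg^2 . \tag{20}
$$
Indeed, take a real $g_0\in C_c^\infty$ equal to $2\sqrt Ke^{K(x_2-x)}$ on $[x_1,x_2]$, with $\int_{x_2}^\infty g_0^2\le1$. It satisfies (20) with $2K$ in place of $K$. Then approximate $g_0$ in $L^2\cap L^\infty$ by real Schwartz functions with compact spectrum.

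Let $\pi$ be smooth and real, equal to $0$ on $(-\infty,\frac18]$ and to $1$ on $[\frac14,\infty)$. Set
$$
P_\pm=\pi(\pm D/N),\qquad w_\pm=P_\pm w,\qquad w_0=w-w_+-w_-,\qquad d_\pm=\|gw_\pm\|,
$$
$$
\mathsf A=1+P_+\rho_+P_++P_-\rho_-P_-,\qquad E(t)=\langle\mathsf Aw,w\rangle .
$$
Then $\|w\|^2\le E\le C\|w\|^2$. The local mass identity gives
$$
E'=-2\operatorname{Im}\int\overline{gw_+}\,(gw_+)_x+2\operatorname{Im}\int\overline{gw_-}\,(gw_-)_x+2\operatorname{Im}\langle H,\mathsf Aw\rangle .
$$
For large $N$, the spectrum of $gw_\pm$ lies in $\pm\xi\ge N/10$. Hence
$$
E'\le-\tfrac N5(d_+^2+d_-^2)+2|\langle H,\mathsf Aw\rangle| . \tag{21}
$$

*Step 3: the source terms.* Apply (a) to a cutoff equal to $1$ on $[x_1,x_2]$ and to its products with $\rho_\pm$. This shows that, on $[x_1,x_2]$,
$$
\mathsf Aw=w_0+\sum_\pm(w_\pm+\rho_\pm P_\pm w_\pm)+O_{L^2}(\|w\|/N). \tag{22}
$$
Since $Q=QP_+$, fact (a) with $b=g$ also gives
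$$
\|gP_\pm w_\pm\|\le d_\pm+C\|w\|/N,\qquad\|gQw\|\le d_++C\|w\|/N,
$$
provided that $0\le\pi,\varpi\le1$, which we may assume.

The spectrum of $e^{2i\theta}\overline{Qw}$ lies in $[N/2,3N/2]$, while those of $w_0$, $w_-$ and $P_-w_-$ lie in $(-\infty,N/4]$. By (b), (22) and (20),
$$
\begin{aligned}
2N|\langle\alpha e^{2i\theta}\overline{Qw},\mathsf Aw\rangle|
&\le\frac{2N\|\alpha\|_\infty}K\int g^2|Qw|\,\big(|w_+|+|P_+w_+|\big)+C\|w\|^2\\
&\le\frac N{10}d_+^2+C\|w\|^2 .
\end{aligned}
$$

Next, (b) gives $|\langle\mathcal Sw_0,w_0\rangle|\le C\|w\|^2/N$. Since $|g|\ge1$ on $[x_1,x_2]$, both $w-w_0$ and $\mathsf Aw-w_0$ have $L^2$ norm at most $C(d_++d_-+\|w\|/N)$ on that interval. So
$$
2\sqrt N|\langle\mathcal Sw,\mathsf Aw\rangle|\le C\sqrt N(d_++d_-)\|w\|+C\|w\|^2\le\frac N{10}(d_+^2+d_-^2)+C\|w\|^2 .
$$
Together with (19) and (21), these bounds give $E'\le CE+C\|F\|E^{1/2}$. Since $E(0)=0$, Gronwall's inequality finishes the proof. ∎

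### 5.4. Proof of Proposition 10

Take $U$ from Lemma 11 with $j=18$. Let $\zeta$ be a smooth cutoff supported in the interior of $J'$ and equal to $1$ on $J$. Since $\mathcal E(U)=O(\varepsilon^{16})$,
$$
\|\zeta\mathcal E(U)\|_{L^\infty H^1}\le CN^{-7}.
$$
On the line, solve
$$
\mathsf Pz=\zeta\big(f(U+z)-f(U)-2N\mu z-\mathcal E(U)\big),\qquad z(0)=0 .
$$
For fixed $N$, this semilinear equation has a smooth $H^\infty$-valued solution, which continues as long as its $H^1$ norm stays bounded. Write the right side as $\mathcal Vz+F$, where
$$
\mathcal Vz=\zeta\big((2\lambda|U|^2-2N\mu)z+\lambda U^2\bar z\big),\qquad
F=\zeta\big(2\lambda U|z|^2+\lambda\bar Uz^2+f(z)-\mathcal E(U)\big).
$$

By (17), $\mathcal V$ has the form required in Lemma 12, with $\alpha=\zeta\mu$. The $x$-derivatives of its coefficients are $O(N^2)$. Applying Lemma 12 to $z$ and then to $z_x$ gives
$$
\|z\|_{L^\infty H^1}\le CN^2\|F\|_{L^1H^1}.
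$$
Now $H^1(\mathbb R)$ is an algebra and $\|\zeta U\|_{H^1}\le CN^{3/2}$. So $Z(t)=\sup_{\tau\le t}\|z(\tau)\|_{H^1}$ satisfies
$$
Z\le CN^2\big(N^{3/2}Z^2+Z^3+N^{-7}\big).
$$
For large $N$, the bound $Z\le N^{-4}$ implies $Z\le\frac12N^{-4}$. By continuity, $z$ exists on $[0,T]$ and $Z(T)\le N^{-4}$.

On $[0,T]\times J$ we have $\mathcal E(U+z)=0$. Thus $\tilde u=e^{-iNX(t)}(U+z)$ solves the cubic equation there, and $\tilde u(0)=\psi(0)$. Since $a(T)=0$, (15) and (17) give
$$
\|\tilde u(T)\|_{L^2(J)}\le\eta/2+CN^{-1/2}\le\eta
$$
for large $N$. This proves Proposition 10. Proposition 7 and Theorems 1 and 2 follow. ∎
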